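\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\skewo}{skew}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dn}{\bar{\nabla}}

\begin{document}
\begin{center}
\begin{LARGE}
Atomistic plates at positive temperature and\\[2mm] the time dependent von Kármán equations
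\end{LARGE}
\\[0.7cm]
Claude. Autonomous unpublished manuscript
\\[1cm]
\end{center}

\begin{abstract}
We consider a periodic crystalline plate with $N\times N$ cells and finitely many layers at a temperature of order $N^{-2}$, where thermal fluctuations reach the geometrically nonlinear regime. We prove that the Gibbs distribution of the deflection converges to the renormalized von Kármán measure of Nelson and Peliti. Under Newton's equations the deflection converges in law, for all times, to an infinite energy solution of the \emph{von Kármán plate equations}, without noise or friction. These solutions are unique and form a global flow which preserves the measure. The renormalization corresponds to a logarithmic thermal contraction of the plate.
\end{abstract}

\section{Introduction}

The purpose of this paper is to justify von Kármán's plate theory, both static and dynamic, as the effective description of an atomistic plate at positive temperature.

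At zero temperature the passage to this theory is well understood. Friesecke, James and Müller obtained the von Kármán functional from three dimensional elasticity \cite{FJM02,FJM06}, and Abels, Mora and Müller derived the evolution equations \cite{AMM}. Starting from interacting atoms, Braun and Schmidt found the functional, including a version for finitely many layers \cite{BrS}. Buchberger and Schmidt then showed that solutions of Newton's equations converge along subsequences to weak solutions of the plate equations \cite{BuS}. For a film with few layers and side length $N=1/\eps$ in atomic units, these results require an energy per atom of order $\eps^4$.

This excludes thermal motion in the regime where it matters. A deflection comparable to the thickness costs a total energy of order $\eps^2$. Fluctuations therefore become nonlinear when $k_BT\sim\eps^2$, that is, when the side length reaches the so-called thermal length. By equipartition the energy \emph{per atom} is then of order $\eps^2$. For graphene at room temperature the thermal length is at most a few nanometers \cite{BKNS}. Following Nelson and Peliti \cite{NP}, physicists describe such plates by the formal Gibbs measure of the von Kármán energy and compare its predictions with molecular dynamics for lattice models, see e.g.\ \cite{BKNS}. To our knowledge, neither this measure nor an associated dynamics has been derived from a particle model. Rigorous work on elasticity at positive temperature, such as \cite{KL,ABKM}, concerns bulk free energies and Gaussian fluctuations.

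Theorem~\ref{thm:main} provides such a derivation for a large class of frame indifferent interactions. It shows that the atomistic Gibbs measure converges to the Nelson--Peliti measure, that the von Kármán equations have a unique global flow preserving this measure, and that the Newtonian dynamics converges to this flow. No subsequences are taken and no noise is added to Newton's equations. The limiting deflection does not even belong to $H^1$. Its gradient is as rough as the two dimensional free field, so the assertion on the flow is an analogue for plates of Bourgain's theorem on the cubic Schrödinger equation \cite{Bou}. Data out of equilibrium are treated in Theorem~\ref{thm:noneq}. Throughout we use periodic boundary conditions, keep the number of layers fixed, and assume that stretching and bending decouple in the linearized energy, as they do for mirror symmetric plates.

On the atomistic side we first compare the Gibbs measure roughly with the harmonic crystal. Here we split a configuration into a Gaussian part and a shift, in the spirit of \cite{BG}, and compare neighboring rotations as in \cite{FJM02}. We then construct virtual displacements which bend the plate and rotate its thermal vibrations along with it. They refine the test functions of \cite{AMM,BuS} and identify both the measure and the equation of motion. On the continuum side we use Nelson's estimate \cite{Nel} and the compactness method of \cite{AC,BTT}, which by itself gives no uniqueness. Uniqueness follows by combining a normal form, cf.\ \cite{Sha}, with the logarithmic Gronwall argument of Yudovich \cite{Yud} and Sedenko \cite{Sed}. The cancellation behind the sharp regularity of the Airy function \cite{FHLT} turns out to yield a Lipschitz constant with exactly one logarithm.

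\subsection{Notation}
We write $a=(a',a_3)\in\R^3$ and identify $\R^2$ with $\R^2\times\{0\}$. For $\xi\in\R^2$ let $\Omega(\xi)=e_3\otimes\xi-\xi\otimes e_3\in\mathfrak{so}(3)$. We fix a lattice $\mathcal L=\Z b_1+\Z b_2\subset\R^2$ of covolume one and set $\mathbb T=\R^2/\mathcal L$, $\mathcal L^*=\{k:k\cdot b_i\in2\pi\Z\}$ and $\mathcal L_N=\mathcal L/N\mathcal L$. The Fourier projection onto the frequencies $0<|k|\le n$ is $P_n$, and $\mathcal Y_n$ is the space of real functions in its range. For $f$ on $\mathcal L_N$ we put $\langle f\rangle=\eps^2\sum_jf(j)$, $\|f\|_r=\langle|f|^r\rangle^{1/r}$ and $\hat f(k)=\langle fe^{-i\eps k\cdot j}\rangle$. The $L^2$ norm with respect to a probability measure $\gamma$ is $\|\cdot\|_\gamma$. Constants $c,C>0$ do not depend on $N$ or on frequency cutoffs, and these parameters are always taken to be large.

\section{Models and results}

\subsection{Kinematics of the atomic model}
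The reference configuration $\Lambda\subset\R^3$ is a union of $\nu\ge1$ translates of $\mathcal L$, called species, whose heights sum to zero. The range of the interaction is a finite cluster $\mathcal C\subset\Lambda$. We assume that it contains an atom of every species and a block $c^0+\{0,1,2\}b_1+\{0,1,2\}b_2$. In particular, $\mathcal C$ and $\mathcal C+b_i$ share three non-collinear atoms.

Let $\mathcal V$ be the space of families $F=(F_c)_{c\in\mathcal C}$ in $\R^3$ with zero sum. For an arbitrary family, $[F_c]\in\mathcal V$ denotes the result of subtracting the mean. We set $Z=[c]$ and define the discrete gradient by $\dn y(j)=[y(j+c)]$, $j\in\mathcal L$. We consider the deformations
\[
y(a)=a+\eps^2E_Na'+\eps\zeta(a),\qquad
\zeta\in\mathcal X_N=\Big\{\zeta:\Lambda/N\mathcal L\to\R^3:\ \sum_a\zeta(a)=0\Big\}.
\]
The symmetric $2\times2$ matrix $E_N$ determines the periodic box and is fixed in \eqref{eq:EN} below. The deflection $v_N=v_N(\zeta)$ is the empirical field of the vertical displacements $\eps\zeta_3$ on $\mathbb T$, that is,
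\[
\hat v_N(k)=\frac{\eps^2}{\nu}\sum_{a\in\Lambda/N\mathcal L}\eps\zeta_3(a)e^{-i\eps k\cdot a'},\qquad k\in\mathcal L^*.
\]

\subsection{The energy and the quadratic forms}
The energy per period is $E_{\rm atom}(y)=\sum_{j\in\mathcal L_N}W(\dn y(j))$, where $W:\mathcal V\to[0,\infty]$ is a Borel function such that
\begin{itemize}
\item[(W1)] $W(RF)=W(F)$ for all $R\in SO(3)$,
\item[(W2)] $W(Z)=0$ and $W$ is $C^4$ near a ball $\{|F-Z|\le r_0\}$, $r_0>0$,
\item[(W3)] $W(F)\ge c_0\dist^2(F,SO(3)Z)$ for some $c_0>0$.
\end{itemize}
Let $\mathbb A=D^2W(Z)$ and $Q(F)=\mathbb AF\cdot F$. The kernel of $\mathbb A$ is $\mathfrak{so}(3)Z$. A \emph{shift} is a family $\beta=(\beta_a)$ of vectors which depend only on the species of $a$ and sum to zero over the species. Stretching, bending and shifting of a cluster are described by
\[
\mathsf m(E)=[Ec'],\qquad \mathsf b(B)=\big[\tfrac12(c'\cdot Bc')e_3-c_3Bc'\big],\qquad \mathsf r(\beta)=[\beta_c]
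\]
for $E,B\in\R^{2\times2}$. For symmetric $E,B$ we have
\begin{equation}\label{eq:pos}
Q\big(\mathsf m(E)+\mathsf b(B)+\mathsf r(\beta)\big)\ge c\,(|E|^2+|B|^2+|\beta|^2).
\end{equation}
Indeed, suppose the argument equals $AZ$ with $A$ skew. The third components on the block give $B=0$. Then $Eb_i=Ab_i$, so that $E=0$ and $A=0$, and finally $\beta=0$. Our last assumption is that the relaxed form has no mixed term:
\begin{itemize}
\item[(W4)] $\min_\beta Q(\mathsf m(E)+\mathsf b(B)+\mathsf r(\beta))=\mathbb SE:E+\mathbb BB:B$ for all symmetric $E,B$.
\end{itemize}
This holds if the model is invariant under reflection at the midplane, as that reflection fixes $\mathsf m(E)$ and reverses $\mathsf b(B)$, cp.\ the antiplane symmetry in \cite{BrS}. The symmetric tensors $\mathbb S$ and $\mathbb B$ are positive definite, and
\[
\omega(k):=\big(\mathbb B(k\otimes k):k\otimes k\big)^{1/2}\asymp|k|^2.
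\]

Let $\beta(E,B)$ be the minimizer in (W4) and $\mathsf g(E,B)=\mathsf m(E)+\mathsf b(B)+\mathsf r(\beta(E,B))$. For $h=\mathsf g(E,B)+AZ$ with $A$ skew, minimality gives
\begin{equation}\label{eq:orth}
\mathbb Ah\cdot\big(A'Z+\mathsf m(E')+\mathsf b(B')+\mathsf r(\beta')\big)=\mathbb SE:E'+\mathbb BB:B'
\end{equation}
for skew $A'$, symmetric $B'$ and all $E',\beta'$. Differentiating $DW(e^{tA}Z)=0$ twice we get $D^3W(Z)[AZ,AZ,\cdot]=-\mathbb AA^2Z$. So the cubic form of $W$ vanishes on $\mathfrak{so}(3)Z$. Moreover, $-\Omega(\xi)^2Z$ equals $\mathsf m(\xi\otimes\xi)$ up to a shift, whence
\begin{equation}\label{eq:cubic}
D^3W(Z)[\Omega(\xi)Z,\Omega(\xi)Z,h]=\mathbb SE:\xi\otimes\xi .
\end{equation}

\subsection{Gibbs measures and equations of motion}
The harmonic crystal is the Gaussian measure $\gamma_N$ on $\mathcal X_N$ with density proportional to $e^{-\|\zeta\|_*^2/2}$, where $\|\zeta\|_*^2=\sum_jQ(\dn\zeta(j))$. We fix an arbitrary symmetric matrix $E_0$, the applied strain, and define symmetric matrices $E_N^{\rm th}$ and $E_N$ by
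\begin{equation}\label{eq:EN}
\mathbb SE^{\rm th}_N:E=\frac12\int D^3W(Z)[\dn\zeta(0),\dn\zeta(0),\mathsf g(E,0)]\,d\gamma_N,\qquad E_N=E_0-E_N^{\rm th}.
\end{equation}
Thus $E_0$ is measured from the thermally contracted state. Lemma~\ref{lem:harm} shows that
\begin{equation}\label{eq:log}
E_N^{\rm th}=\frac{\log N}{8\pi^2}\int_{S^1}\frac{\xi\otimes\xi}{\omega(\xi)^2}\,d\xi+O(1).
\end{equation}

The atoms have unit mass and the temperature is $\eps^2$. With
\[
F(j)=Z+\eps\dn\zeta(j)+\eps^2\mathsf m(E_N),\qquad U(\zeta)=\eps^{-2}\sum_{j\in\mathcal L_N}W(F(j)),
\]
the Gibbs measure is the probability measure $\mu_N\propto e^{-U}d\zeta$ on $\mathcal X_N$. Measuring time in units of $N^2$, Newton's equations read
\begin{equation}\label{eq:newton}
\eps^2\partial_t\zeta=p,\qquad\eps^2\partial_tp=-\nabla U(\zeta).
\end{equation}
In thermal equilibrium $\zeta$ has law $\mu_N$ and $p$ is an independent standard Gaussian vector in $\mathcal X_N$. We call this joint law $\mathbb P_N$. Let $t_N$ be the first time at which $\max_j|F(j)-Z|\ge r_0$. Solutions are frozen from $t_N$ on.

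We turn to the continuum model. For a matrix field $G$ on $\mathbb T$ let $\mathcal PG=\mathbb S\sym(G+\nabla u)$, where $u:\mathbb T\to\R^2$ is chosen such that $\Div\mathcal PG=0$. The operator $\mathcal P$ is bounded on $L^2$, vanishes on gradients and satisfies $\int\mathcal PG:G'=\int\mathbb S^{-1}\mathcal PG:\mathcal PG'$. Let $\gamma$ be the law of the real stationary Gaussian field $v$ with $\hat v(0)=0$ and $\E|\hat v(k)|^2=\omega(k)^{-2}$. With $C_n=\sum_{0<|k|\le n}\omega(k)^{-2}k\otimes k$ we define strain, stress and force by
\[
G_n=E_0+\tfrac12(\nabla P_nv\otimes\nabla P_nv-C_n),\qquad\sigma_n=\mathcal PG_n,\qquad\mathcal N_n=P_n\Div\Div(\sigma_nP_nv),
\]
and the energies by
\[
V_n=\frac12\int\sigma_n:G_n-\E_\gamma\frac12\int\sigma_n:G_n,\qquad H_n=\frac12\int\mathbb B\nabla^2P_nv:\nabla^2P_nv+V_n.
\]
Since $\Div\sigma_n=0$, we have for $v,\phi\in\mathcal Y_n$
\begin{equation}\label{eq:DV}
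DV_n(v)\phi=\int\sigma_n:\nabla v\otimes\nabla\phi=-\int v\,\sigma_n:\nabla^2\phi=-\int\mathcal N_n(v)\phi .
\end{equation}
By Lemma~\ref{lem:cont}, $\sigma_n$, $\mathcal N_n$ and $V_n$ have limits $\sigma$, $\mathcal N=\Div\Div(\sigma v)$ and $V$, which are defined $\gamma$-almost everywhere, and $e^{-V}$ is integrable. The \emph{Nelson--Peliti measure} is the probability measure $\mu\propto e^{-V}\gamma$. The von Kármán equations are
\begin{equation}\label{eq:vK}
\nu\,\partial_t^2v+\Div\Div(\mathbb B\nabla^2v)=\Div\Div\big(\sigma(v)v\big),
\end{equation}
the in-plane equation $\Div\sigma=0$ being contained in the definition of $\sigma$.

Let $\mathcal Z$ be the Polish space of pairs $(v,\dot v)$ of real Fourier series with zero mean, with the topology of convergence of every coefficient. Let $\mathfrak w$ be white noise with $\E|\hat{\dot v}(k)|^2=1/\nu$ for $k\ne0$, and let $\rho=\mu\otimes\mathfrak w$.

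\begin{definition}
A \emph{Gibbs solution} of \eqref{eq:vK} is a random element $(v,\dot v)$ of $C([0,\infty);\mathcal Z)$ which has law $\rho$ at every time and almost surely satisfies $\partial_t\hat v=\hat{\dot v}$ and
\begin{equation}\label{eq:weak}
\nu\hat{\dot v}(t,k)=\nu\hat{\dot v}(0,k)+\int_0^t\big(-\omega(k)^2\hat v(s,k)+\widehat{\mathcal N(v(s))}(k)\big)\,ds\qquad\text{for all }t,k.
\end{equation}
\end{definition}

\subsection{Main result}

\begin{theorem}\label{thm:main}
Assume {\rm(W1)--(W4)}.
\begin{enumerate}
\item[a)] There is an $\alpha>0$ such that, for $K=N^\alpha$, the law of $P_Kv_N$ under $\mu_N$ and the law of $P_Kv$ under $\mu$ differ by at most $CK^{-1/4}$ in total variation.
\item[b)] Gibbs solutions exist. Two Gibbs solutions on the same probability space with the same initial data coincide almost surely. There is a measurable map $\Phi:\mathcal Z\to C([0,\infty);\mathcal Z)$ such that every Gibbs solution is almost surely the image of its initial data under $\Phi$. The maps $\Phi_t$ preserve $\rho$, and $\Phi_{t+s}=\Phi_t\circ\Phi_s$ holds $\rho$-almost everywhere. Almost every path is continuous in $H^{r}\times H^{r-2}$ for all $r<1$.
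\item[c)] Let $(\zeta,p)$ solve \eqref{eq:newton} with initial law $\mathbb P_N$. Then $\mathbb P_N(t_N\le T)\to0$ for every $T<\infty$, and $(v_N,\partial_tv_N)$ converges in law in $C([0,\infty);\mathcal Z)$ to the Gibbs solution.
\end{enumerate}
\end{theorem}

\begin{remark}
Any temperature $\vartheta\eps^2$ with fixed $\vartheta>0$ is covered by replacing $W$ with $W/\vartheta$ and rescaling time. So the side length may be an arbitrarily large fixed multiple of the thermal length. Likewise $E_0$ may be compressive beyond the buckling threshold. For $\omega(k)^2=\varkappa|k|^4$, formula \eqref{eq:log} describes a relative contraction by $\frac{k_BT}{8\pi\varkappa}\log N$ to leading order, the negative thermal expansion known from the physics of membranes.
\end{remark}

\begin{example}
(i) The films of \cite{BrS,BuS} with $\nu\ge2$ layers are included if their cell and surface energies are $C^4$ near the reference state and antiplane symmetric. One takes for $W$ a quarter of the energy of $2\times2$ columns of cells. No growth condition on $DW$ is needed.

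(ii) In the same lattice, consider nearest and next-to-nearest neighbor potentials of Lennard-Jones type with nondegenerate minima of value zero at $1$ and $\sqrt2$. Here (W3) holds near $SO(3)Z$, and we set $W=\infty$ outside a small neighborhood. Then $\mu_N$ is the Gibbs measure of the unbroken crystal. By c), the motion solves the original Newton equations on $[0,T]$ with probability tending to one.

(iii) The Seung--Nelson model \cite{SN}, used for instance in \cite{BKNS}, is a triangular lattice of springs with the bending energy $\sum|\mathbf n_I-\mathbf n_J|^2$, summed over the normals of adjacent triangles. It is included with $\nu=1$, by distributing the terms with positive weights over blocks of $3\times3$ atoms.
\end{example}

\section{Preparations}

\subsection{Gaussian tools}
We use the following standard facts, see \cite{Jan} and, for (G3), \cite{Bor}. Gradients and distances refer to the Cameron--Martin norm, which for $\gamma_N$ is $\|\cdot\|_*$. Tensors carry the Hilbert--Schmidt norm $|\cdot|$.
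\begin{itemize}
\item[(G1)] Let $f$ be a Hilbert space valued polynomial of degree at most $d$ in a Gaussian vector, or an $L^2$ limit of such polynomials. Then $\|f\|_{L^r}\le(r-1)^{d/2}\|f\|_{L^2}$ for $r\ge2$, and $|f|>t\|f\|_{L^2}$ has probability at most $C\exp(-ct^{2/d})$. Moreover $\Var f\le\|\nabla f\|_{L^2}^2\le d\|f\|_{L^2}^2$. For orthogonal jointly Gaussian variables $z_i$, Wick products satisfy
\[
\E\Big|\sum c_{i_1\dots i_d}:\!z_{i_1}\cdots z_{i_d}\!:\Big|^2\le d!\sum|c_{i_1\dots i_d}|^2\,\E|z_{i_1}|^2\cdots\E|z_{i_d}|^2 .
\]
\item[(G2)] For a standard Gaussian vector $\xi$ and a symmetric matrix $M$ one has $\Var(\xi\cdot M\xi)=2|M|^2$, and $\E e^{t(\xi\cdot M\xi-\operatorname{tr}M)}\le e^{2t^2|M|^2}$ if $|t|\,\|M\|_{\rm op}\le\frac14$.
\item[(G3)] The distance to a set of Gaussian measure at least $\frac12$ is stochastically dominated by the positive part of a standard normal variable.
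\end{itemize}

\subsection{The harmonic crystal}
We represent lattice frequencies $k\in\mathcal L^*/N\mathcal L^*$ by vectors of minimal length, so that $\kappa=\eps k$ lies in the closed Brillouin zone. Let $\hat\zeta_c(k)=\eps^2\sum_a\zeta(a)e^{-i\kappa\cdot a'}$, where $a$ runs through the species of $c$. There is a unique decomposition
\[
\hat\zeta_c(k)=u+\eta\,(e_3-ic_3\kappa)+\beta_c
\]
with $u=u(k)\in\mathbb C^2$, $\eta\in\mathbb C$ and a complex shift $\beta$. Here $\hat v_N(k)=\eps\eta$, and $u=0$, $\eta=0$ for $k=0$. Put $\mathfrak n(k)=|\kappa||u|+|\kappa|^2|\eta|+|\beta|$.

\begin{lemma}\label{lem:harm}
Extend $Q$ as a Hermitian form. Then $Q(\widehat{\dn\zeta}(k))\asymp\mathfrak n(k)^2$ and
\begin{gather}
\widehat{\dn\zeta}(k)=\eta\,\Omega(i\kappa)Z+\mathsf m(iu\otimes\kappa)-\eta\,\mathsf b(\kappa\otimes\kappa)+\mathsf r(\beta)+O(|\kappa|\mathfrak n(k)),\label{eq:symbol}\\
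c\|\dn\zeta\|_2\le\|\zeta\|_*\le CN\|\dn\zeta\|_2.\label{eq:norms}
\end{gather}
Under $\gamma_N$ different frequencies are uncorrelated, and
\begin{gather}
\|\mathfrak n(k)\|_{\gamma_N}+\|\widehat{\dn\zeta}(k)-\hat v_N(k)\Omega(ik)Z\|_{\gamma_N}\le C\eps,\qquad
\|\widehat{\dn\zeta}(k)\|_{\gamma_N}+\|u(k)\|_{\gamma_N}\le\frac{C}{1+|k|},\label{eq:var}\\
\|\hat v_N(k)\|_{\gamma_N}^2=\omega(k)^{-2}\big(1+O(\eps|k|)\big)\qquad(k\ne0),\label{eq:varv}\\
\|\dn\zeta(j)\|_{\gamma_N}^2\le C\log N,\qquad\|\eps\zeta(j+c)-P_nv_N(\eps j)e_3\|_{\gamma_N}\le C/n\label{eq:point}
\end{gather}
for $c\in\mathcal C$ and $n\le\sqrt N$. Furthermore, \eqref{eq:log} holds.
\end{lemma}

\begin{proof}
We have $\widehat{\dn\zeta}(k)=[e^{i\kappa\cdot c'}\hat\zeta_c(k)]$, and expanding the exponential gives \eqref{eq:symbol}. For small $\kappa$, \eqref{eq:symbol} and \eqref{eq:pos} imply $Q\asymp\mathfrak n^2$, because $|\sym(u\otimes\kappa)|\ge|u||\kappa|/\sqrt2$. For the other $\kappa$ it suffices by compactness to show that $Q([e^{i\kappa\cdot c'}\hat\zeta_c])=0$ forces $\hat\zeta=0$. In that case $a\mapsto e^{i\kappa\cdot a'}\hat\zeta_a$ is an infinitesimal rigid motion on every cluster, and by the overlap of the clusters on all of $\Lambda$. Being bounded it is constant, and it vanishes since $\kappa\notin\mathcal L^*$.

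By Parseval's identity $\|\zeta\|_*^2=N^2\sum_kQ(\widehat{\dn\zeta}(k))$. Together with \eqref{eq:symbol} this gives \eqref{eq:norms}, the absence of correlations and \eqref{eq:var}. The variance of $\eta$ is $\eps^2$ divided by the minimum of $Q(\widehat{\dn\zeta}(k))$ under the constraint $\eta=1$. By \eqref{eq:symbol} and (W4) this minimum is $\omega(\kappa)^2(1+O(|\kappa|))$, and it is comparable to $|\kappa|^4$. This proves \eqref{eq:varv}. As $\|\eps e^{i\kappa\cdot c'}\hat\zeta_c(k)-\hat v_N(k)e_3\|_{\gamma_N}\le C\eps/(1+|k|)$, summing squares gives \eqref{eq:point}. Finally, \eqref{eq:cubic}, \eqref{eq:var} and \eqref{eq:varv} yield
\[
E_N^{\rm th}=\frac12\sum_{k\ne0}\big(\omega(k)^{-2}k\otimes k+O(\eps/|k|)\big)+O(\eps^2),
\]
and comparison with an integral gives \eqref{eq:log}.
\end{proof}

\subsection{Auxiliary results in the continuous setup}
The symbol of $\mathcal P$ at $q=0$ is $\mathbb S$. For $q\ne0$ and a unit vector $\mathbf t\perp q$ it is
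\[
\mathcal P(q)G=\frac{\mathbf t\cdot G\mathbf t}{\mathbb S^{-1}(\mathbf t\otimes\mathbf t):\mathbf t\otimes\mathbf t}\;\mathbf t\otimes\mathbf t .
\]
For frequencies $k_1,k_2,k_3\neq0$ we write
\[
q=k_1+k_2,\quad k=q+k_3,\quad M_1=\max(|k_1|,|k_2|),\quad M_2=\max(|k_3|,|k|)
\]
and $b=\frac12\mathcal P(q)(k_1\otimes k_2):k\otimes k$. Since $\mathbf t\cdot k_1=-\mathbf t\cdot k_2$ and $\mathbf t\cdot k=\mathbf t\cdot k_3$,
\begin{equation}\label{eq:null}
|\mathcal P(q)(k_1\otimes k_2)|\le C\min(|k_1|,|k_2|)^2,\qquad|b|\le C\min(|k_1|,|k_2|)^2\min(|k_3|,|k|)^2 .
\end{equation}
These bounds are trivially true for $q=0$. We will also use, for $R\geq0$,
\begin{equation}\label{eq:weight}
\frac{|b|^2}{\prod_i\omega(k_i)^2}\le\frac{C|k|^4}{M_1^4M_2^4},\qquad
\sum_{k_1+k_2=q,\ M_1\ge R}M_1^{-4}\le\frac C{(1+|q|+R)^{2}},
\end{equation}
and the analogue of the last bound for $M_2$ and $k-k_3=q$.

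Wick's formula under $\gamma$ gives, for $|k|\le n$,
\begin{equation}\label{eq:chaos}
\widehat{\mathcal N_n(v)}(k)=\lambda_n(k)\hat v(k)+\sum_{k_1+k_2+k_3=k,\ |k_i|\le n}b\,:\!\hat v(k_1)\hat v(k_2)\hat v(k_3)\!:\,,
\end{equation}
where $\lambda_n(k)=-\mathbb SE_0:k\otimes k+2\sum_{0<|k_3|\le n}b(k,-k_3,k_3)\omega(k_3)^{-2}$. By \eqref{eq:null}, $\lambda_n$ has a limit $\lambda$, and $|\lambda_n(k)|\le C|k|^2$ and $|\lambda(k)-\lambda_n(k)|\le C|k|^4n^{-2}$.

\begin{lemma}\label{lem:cont}
The limits $\sigma$, $\mathcal N$ and $V$ exist in $L^2(\gamma;H^{-s})$ for $s>0$, in $L^2(\gamma;H^{-2})$ and in $L^2(\gamma)$, respectively. We have $\mathcal N=\Div\Div(\sigma v)$ and
\[
\E_\gamma\|\mathcal N-\mathcal N_n\|^2_{H^{-2}}+\|V-V_n\|^2_\gamma\le C/n,\qquad\|\hat{\mathcal N}(k)\|_\gamma^2\le C\log(2+|k|).
\]
For every $r<\infty$ the functions $e^{-V_n}$ are bounded in $L^r(\gamma)$, and $\|e^{-V}-e^{-V_n}\|_{L^1(\gamma)}\le Cn^{-1/2}$.
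\end{lemma}

\begin{proof}
By (G1), \eqref{eq:null} and \eqref{eq:weight}, $\hat\sigma_n(q)$ converges in $L^2(\gamma)$ and
\begin{equation}\label{eq:sigma}
\|\hat\sigma_n(q)\|_\gamma^2\le C(1+|q|)^{-2}.
\end{equation}
So $\sigma_n$ converges. Since $P_nv\to v$ in $H^{1-s}$, the products $\sigma_nP_nv$ converge in probability to $\sigma v$ as distributions. By \eqref{eq:chaos} and \eqref{eq:weight}, for $m\geq n$,
\[
\E_\gamma\|\mathcal N_m-\mathcal N_n\|^2_{H^{-2}}\le Cn^{-2}+C\sum_q(1+|q|)^{-2}(n+|q|)^{-2}\le C/n.
\]
In the same way $\|\hat{\mathcal N}(k)\|_\gamma^2\le C+C\sum_q(1+|q|)^{-2}|k|^4M_2^{-4}\le C\log(2+|k|)$. The Cameron--Martin norm of $\gamma$ is equivalent to the $H^2$ norm. Hence \eqref{eq:DV} and the Poincaré inequality in (G1) give $\|V_m-V_n\|_\gamma^2\le C/n$.

It remains to apply Nelson's argument. Since $\int\sigma_n:G_n=\int\mathbb S^{-1}\sigma_n:\sigma_n\ge0$, \eqref{eq:sigma} shows $V_n\ge-C\log n$. Given a large $t$, choose $n=e^{ct}$ such that $V_m\ge1-t$ for all $m\le n$. For $m>n$, (G1) gives
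\[
\gamma(V_m<-t)\le\gamma(|V_m-V_n|>1)\le C\exp(-cn^{1/4}).
\]
This bounds all moments of $e^{-V_m}$. The last claim follows by Hölder's inequality.
\end{proof}

The next lemma says that on typical configurations the Lipschitz constant of $\mathcal N_n$ is $O(\log n)$.

\begin{lemma}\label{lem:lip}
There are functions $\Xi_n(v)\ge1$ and a constant $C_1$ such that $(\Xi_n-C_1\log n)_+\to0$ in $L^2(\mu)$ and
\[
\|\mathcal N_n(v)-\mathcal N_n(v')\|_{H^{-1}}\le C\big(\Xi_n(v)+\Xi_n(v')\big)\|P_n(v-v')\|_{H^1}\qquad\text{for all }v,v'.
\]
\end{lemma}

\begin{proof}
For dyadic $M$ let $v_M$ be the part of $v$ with $M\le|k|<2M$. Define pointwise
\[
s_M(v)^2=M^2v_M^2+M^{-2}|\nabla^2v_M|^2,\qquad S(v)^2=\sum_Ms_M(v)^2,
\]
and set $\Xi_n(v)=1+\|\sigma_n(v)\|_{L^\infty}+\|S(P_nv)\|_{L^\infty}^2$. As $\mathcal P$ vanishes on gradients,
\[
\mathcal P(\nabla v_M\otimes\nabla w_{M'})=-\mathcal P(w_{M'}\nabla^2v_M)=-\mathcal P(v_M\nabla^2w_{M'}).
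\]
We use the first form if $M\le M'$ and the second otherwise. The sum of the arguments of $\mathcal P$ is then pointwise at most $\sum\frac{\min(M,M')}{\max(M,M')}s_M(v)s_{M'}(w)\le CS(v)S(w)$. Therefore
\[
\|\mathcal P(\nabla v\otimes\nabla w)\|_{L^2}\le C\|S(v)\|_{L^\infty}\|w\|_{H^1}.
\]
For $v,v',\phi\in\mathcal Y_n$ and $w=v-v'$, \eqref{eq:DV} shows that $\int(\mathcal N_n(v')-\mathcal N_n(v))\phi$ equals
\[
\int\sigma_n(v):\nabla w\otimes\nabla\phi+\frac12\int\mathbb S^{-1}\mathcal P\big(\nabla(v+v')\otimes\nabla w\big):\mathcal P(\nabla v'\otimes\nabla\phi).
\]
This proves the Lipschitz estimate.

Fix $x\in\mathbb T$. Up to constants, $S(P_nv)(x)^2$ and the entries of $\sigma_n(x)$ are quadratic forms in $v$. These forms are uniformly bounded on $H^2$. This follows from $\sum_k|\hat f_M(k)|\le CM^{-1}\|f_M\|_{H^2}$, which together with \eqref{eq:null} gives
\[
S(f)(x)^2+|\mathcal P(\nabla f\otimes\nabla f)(x)|\le C\sum_{M\le M'}\frac M{M'}\|f_M\|_{H^2}\|f_{M'}\|_{H^2}\le C\|f\|_{H^2}^2.
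\]
Their means and variances are $O(\log n)$. For $\sigma_n$ this is \eqref{eq:sigma}, while $S^2$ is a nonnegative bounded form whose trace is $O(\log n)$. By (G2), each of these quantities $f$ satisfies $\E_\gamma e^{c|f|}\le n^C$. They are trigonometric polynomials in $x$ of degree at most $2n$. By Bernstein's inequality their suprema are at most twice their maxima over a grid of $Cn^2$ points. Thus $\E_\gamma e^{c\Xi_n}\le n^C$. For large $C_1$ it follows that $(\Xi_n-C_1\log n)_+\to0$ in $L^4(\gamma)$, and hence in $L^2(\mu)$.
\end{proof}

At a fixed time the truncation error $P_n\mathcal N-\mathcal N_n$ is not small in $H^{-1}$. We now remove most of it by using its oscillation in time. Below, $\omega$ and $\lambda-\lambda_n$ act as Fourier multipliers.

\begin{lemma}\label{lem:nf}
Let $\nu=1$. There are measurable functions $Y_n,\mathcal E_n$ on $\mathcal Z$, whose values are complex trigonometric polynomials, such that
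\[
\E_\rho\big(\|Y_n\|_{H^{-1}}^2+\|\mathcal E_n\|_{H^{-1}}^2\big)\le Cn^{-c}
\]
and such that along every Gibbs solution $z_n=P_n(\dot v+i\omega v)-Y_n$ is absolutely continuous with
\[
\partial_tz_n=i\omega z_n+\mathcal N_n(v)+(\lambda-\lambda_n)P_nv+\mathcal E_n .
\]
\end{lemma}

\begin{proof}
All terms will be limits of polynomials of bounded degree. By Lemma~\ref{lem:cont} and (G1) it suffices to estimate them under $\gamma\otimes\mathfrak w$. By \eqref{eq:chaos},
\[
P_n\mathcal N=\mathcal N_n+(\lambda-\lambda_n)P_nv+\mathcal R(\mathcal I),\qquad\mathcal I=\{(k_1,k_2,k_3):0<|k|\le n<\max_i|k_i|\},
\]
where $\mathcal R(\mathcal I)$ is the cubic Wick sum restricted to $\mathcal I$. For $\mathcal I'\subset\mathcal I$, \eqref{eq:weight} gives
\begin{equation}\label{eq:R}
\E\|\mathcal R(\mathcal I')\|_{H^{-1}}^2\le C\sum_{\mathcal I'}|k|^2M_1^{-4}M_2^{-4}.
\end{equation}
Let $\delta=1/500$ and $M=n^{1+\delta}$. We first discard three parts of $\mathcal I$.
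\begin{itemize}
\item If $M_1\le n^{1-\delta}$, then $|k_3|>n$, and $k$ lies in an annulus with $Cn^{2-\delta}$ points. The sum in \eqref{eq:R} is at most $Cn^{-\delta}\sum_{M_1\le n}M_1^{-4}\le Cn^{-\delta}\log n$.
\item If $M_2\le n^{1-\delta}$, then $M_1>n$. Summing first over $k_1$ gives $Cn^{-2}\sum_{k,k_3}M_2^{-2}\le Cn^{-2\delta}$.
\item If $\max(M_1,M_2)>M$, then $M_1\ge M/4$. The sum is at most $CM^{-2}\sum_{k,k_3}|k|^2M_2^{-4}\le Cn^{-2\delta}$.
\end{itemize}
The remaining set $\mathcal J$ has at most $CM^6$ elements, and on it the summand in \eqref{eq:R} is at most $n^{-6+6\delta}$.

Write $\hat v(k)=z_k^++z_k^-$ with $z_k^\pm=\frac12(\hat v(k)\pm\hat{\dot v}(k)/(i\omega(k)))$. These variables are orthogonal, and the linear plate equation multiplies them by $e^{\pm i\omega(k)t}$. We expand $\mathcal R(\mathcal J)$ into the Wick products $\mathbf z=\;:\!z_{k_1}^{\iota_1}z_{k_2}^{\iota_2}z_{k_3}^{\iota_3}\!:$ with $\iota\in\{\pm\}^3$, and put
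\[
\Theta_\iota=\iota_1\omega(k_1)+\iota_2\omega(k_2)+\iota_3\omega(k_3)-\omega(k).
\]
Let $\mathcal R^{\rm res}$ collect the terms with $|\Theta_\iota|\le n^{3/2}$.

The product $\Pi=\prod_\iota\Theta_\iota$ is even in each of the four values of $\omega$. It is therefore a homogeneous polynomial of degree $16$ in $(k_1,k_2,k_3)\in\R^6$. It does not vanish at $k_1=k_2=k_3\ne0$, where $\omega(k)=9\omega(k_1)$. By the sublevel estimate for polynomials \cite{CW}, the set $\{|\Pi|\le t\}$ meets a fixed ball in measure at most $Ct^{1/16}$. For a resonant triple, $|\Pi|\le Cn^{-1/2}$ on the cell of $(M^{-1}\mathcal L^*)^3$ at $M^{-1}(k_1,k_2,k_3)$. So there are at most $CM^6n^{-1/32}$ resonant triples, and
\[
\E\|\mathcal R^{\rm res}\|_{H^{-1}}^2\le Cn^{12\delta-1/32}\le Cn^{-c}.
\]

Define $\hat Y_n(k)=\sum b\,\mathbf z/(i\Theta_\iota)$, summed over the nonresonant terms of $\mathcal R(\mathcal J)$ with total frequency $k$. Then $\E\|Y_n\|_{H^{-1}}^2\le Cn^{-3+12\delta}$. Contractions occur only between $z_k^+$ and $z_{-k}^-$, so the linear flow multiplies $\mathbf z$ by $e^{i(\Theta_\iota+\omega(k))t}$. Along a Gibbs solution the chain rule thus gives
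\[
\partial_tY_n=i\omega Y_n+\mathcal R(\mathcal J)-\mathcal R^{\rm res}+D_{\dot v}Y_n[P_M\mathcal N].
\]
By (G1) and Lemma~\ref{lem:cont},
\[
\E\|D_{\dot v}Y_n[P_M\mathcal N]\|_{H^{-1}}^2\le C\,\E\|Y_n\|_{H^{-1}}^2\,\E\|P_M\mathcal N\|_{L^2}^2\le Cn^{-1+14\delta}\log n.
\]
Since $\partial_t(\dot v+i\omega v)=i\omega(\dot v+i\omega v)+\mathcal N$, the lemma holds with $\mathcal E_n=\mathcal R(\mathcal I\setminus\mathcal J)+\mathcal R^{\rm res}-D_{\dot v}Y_n[P_M\mathcal N]$.
\end{proof}

\subsection{Comparison with the harmonic crystal}
The following estimate takes the place of the energy bound of the zero temperature theory.

\begin{proposition}\label{prop:transfer}
If $\gamma_N(\mathcal A)\le e^{-r^2}$ with $r\ge2$, then $\mu_N(\mathcal A)\le\exp(C\log^{24}N-r)$.
\end{proposition}

\begin{proof}
Let $\ell=\log^2N$, $U^{\rm an}=U-\frac12\|\cdot\|_*^2$ and $\partial_if(j)=N(f(j+b_i)-f(j))$.

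\emph{Step 1: A typical set.} Consider the polynomial
\[
T(\zeta)=\eps\sum_j\Big(\mathbb A\mathsf m(E_N)\cdot\dn\zeta+\frac16D^3W(Z)[\dn\zeta,\dn\zeta,\dn\zeta]\Big).
\]
The cubic form vanishes on $\ker\mathbb A$. So it is a sum of products of one component of $\mathbb A\dn\zeta$ and two components of $\dn\zeta$. By \eqref{eq:var}, the Fourier coefficients of $\xi=N\mathbb A\dn\zeta$ have bounded variance. Hence the cubic Wick part of $T$ has variance at most $C(\sum_k(1+|k|)^{-2})^2\le C\log^2N$. The remaining linear part is $O(N\log N)|\widehat{\dn\zeta}(0)|$. Thus $\|T\|_{\gamma_N}\le C\log N$.

Solving the discrete Poisson equation, we write $\xi=\langle\xi\rangle+\sum_i\partial_i^*\xi_i$ with $\|\xi_i(j)\|^2_{\gamma_N}\le C\log N$. Let $\mathcal G$ be the closed set on which
\[
\max_j|\dn\zeta|,\quad|\langle\xi\rangle|,\quad\max_{i,j}|\xi_i|,\quad|T|,\quad\|\nabla T\|_*
\]
are all at most $\ell$. By (G1), $\gamma_N(\mathcal G)\ge\frac12$. Taylor's formula and \eqref{eq:norms} give, for $\zeta_0\in\mathcal G$ and all $\theta\in\mathcal X_N$,
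\begin{equation}\label{eq:onG}
|U^{\rm an}(\zeta_0)|\le|T(\zeta_0)|+C\ell^4\le C\ell^4,\qquad
|DU^{\rm an}(\zeta_0)\theta|\le|DT(\zeta_0)\theta|+C\ell^3\|\dn\theta\|_2\le C\ell^3\|\theta\|_*.
\end{equation}

\emph{Step 2: Rigidity relative to a typical configuration.} Fix $\zeta_0\in\mathcal G$ and any $\theta$. Let $F_0$ and $F$ belong to $\zeta_0$ and $\zeta_0+\theta$, so that $|F_0-Z|\le2\eps\ell$. For each $j$ choose $R=I+\eps\psi\in SO(3)$ minimizing $|F-RF_0|$. Put $\Delta=R^TF-F_0$ and $\mathcal D^2=\eps^{-2}\sum_j|\Delta|^2$. Then
\begin{equation}\label{eq:split}
\eps\dn\theta=\eps\psi F_0+R\Delta,\qquad\sym\psi=-\tfrac\eps2\psi^T\psi .
\end{equation}
Neighboring clusters share three non-collinear atoms. Hence $|R(j+b_i)-R(j)|\le C(|\Delta(j+b_i)|+|\Delta(j)|)$, and so $\|\partial_i\psi\|_2\le C\mathcal D$.

By periodicity, $\sum_j(\theta(j+c^0+b_i)-\theta(j+c^0))=0$. We take the scalar product with $b_i$, insert \eqref{eq:split} and use $-b_i\cdot(R-I)b_i=\frac12|(R-I)b_i|^2$. As a rotation is determined by its action on $b_1$ and $b_2$, this gives
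\[
\sum_j|R-I|^2\le C\sum_j\big(\eps\ell|R-I|+|\Delta|\big).
\]
So $\|\psi\|_2^2\le C\mathcal D_1$, where $\mathcal D_1=\ell^2+\mathcal D$. The discrete Ladyzhenskaya inequality yields $\|\psi\|_4^2\le C\|\psi\|_2(\|\psi\|_2+\sum_i\|\partial_i\psi\|_2)\le C\mathcal D_1^{3/2}$. Since $(\skewo\psi)Z\in\ker\mathbb A$, \eqref{eq:split} now implies
\begin{equation}\label{eq:theta}
\|\theta\|_*\le C\big(\mathcal D+\|\psi\|_4^2+\ell\|\psi\|_2\big)\le C\mathcal D_1^{3/2}.
\end{equation}

\emph{Step 3: A lower bound for the energy.} We claim that
\[
W(F)=W(F_0+\Delta)\ge W(F_0)+DW(F_0)\cdot\Delta+c|\Delta|^2.
\]
By minimality $\Delta\perp\mathfrak{so}(3)F_0$, so $Q(\Delta)\ge c|\Delta|^2$. If $|\Delta|$ is below a small constant, the claim follows from Taylor's formula. Otherwise it follows from (W3), because $F_0\to Z$ uniformly. Frame indifference gives $DW(F_0)\perp\mathfrak{so}(3)F_0$, and so by \eqref{eq:split}
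\[
DW(F_0)\cdot\Delta=\eps DW(F_0)\cdot\dn\theta+\tfrac{\eps^2}2DW(F_0)\cdot\psi^T\psi F_0+O(\eps^2\ell|\psi||\Delta|).
\]
Here $DW(F_0)=\eps^2(\xi+O(\ell^2))$, with $\xi$ evaluated at $\zeta_0$. Summing over $j$ we obtain
\[
U(\zeta_0+\theta)-U(\zeta_0)-DU(\zeta_0)\theta\ge c\mathcal D^2+\tfrac12\langle\xi\cdot\psi^T\psi Z\rangle-C\ell^2\|\psi\|_2^2-C\ell\|\psi\|_2\mathcal D.
\]
Summation by parts shows $|\langle\xi\cdot\psi^T\psi Z\rangle|\le C\ell\|\psi\|_2(\|\psi\|_2+\sum_i\|\partial_i\psi\|_2)\le C\ell\mathcal D_1^{3/2}$. The left hand side above equals $U^{\rm an}(\zeta_0+\theta)+\frac12\|\theta\|_*^2-U^{\rm an}(\zeta_0)-DU^{\rm an}(\zeta_0)\theta$. With \eqref{eq:onG} and \eqref{eq:theta} we arrive at
\[
U^{\rm an}(\zeta_0+\theta)+\tfrac12\|\theta\|_*^2-\|\theta\|_*\ge c\mathcal D^2-C\ell^3\mathcal D_1^{3/2}\ge-C\ell^{12}.
\]

\emph{Step 4: Conclusion.} Let $d(\zeta)$ be the distance from $\zeta$ to $\mathcal G$. Taking for $\zeta_0$ a nearest point, we get $-U^{\rm an}\le C\ell^{12}+\frac12d^2-d$. By \eqref{eq:onG}, $\int e^{-U^{\rm an}}d\gamma_N\ge\frac12e^{-C\ell^4}$. The function $t\mapsto e^{t^2/2-t}1_{t>r}$ is nondecreasing, so (G3) gives
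\[
\mu_N(\mathcal A)\le e^{C\ell^{12}}\Big(e^{r^2/2}\gamma_N(\mathcal A)+\int_r^\infty e^{-t}\,dt\Big)\le2e^{C\ell^{12}-r}.\qedhere
\]
\end{proof}

We call an event \emph{negligible} if its probability is at most $C\exp(-N^c)$. Proposition~\ref{prop:transfer} says that events negligible for $\gamma_N$ are negligible for $\mu_N$. From now on
\[
L=N^{1/3},\qquad K=N^\alpha .
\]
For a function $f$ on $\mathcal X_N$ and a number $t$ we write $f\prec t$, or $f=O_\prec(t)$, if
\[
\sup_{\|\theta\|_*\le K^9}|f(\zeta+\theta)|\le K^mt
\]
outside a $\mu_N$-negligible set, with an exponent $m$ that does not depend on $\alpha$. Only finitely many exponents will occur, and $\alpha$ is fixed so small that all the resulting powers of $K$ are at most $N^{1/12}$. Our bounds are uniform in sites and frequencies, so they hold simultaneously for all of them.

\begin{corollary}\label{cor:poly}
Let $f$ be a polynomial of degree at most four on $\mathcal X_N$. For each $\delta>0$ the event $|f|>N^\delta\|f\|_{\gamma_N}$ is $\mu_N$-negligible, and $f\prec\|f\|_{\gamma_N}$.
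\end{corollary}

\begin{proof}
Apply (G1) and Proposition~\ref{prop:transfer} to $f$ and its derivatives, and expand $f(\zeta+\theta)$ in $\theta$.
\end{proof}

\subsection{The discrete stress}
In the rest of this section $v=P_Lv_N$, and $G_L$, $\sigma_L$ are evaluated at $v$. By \eqref{eq:point}, $\dn\zeta\prec1$ and $F-Z\prec\eps$. So the discrete stress $\tau=\eps^{-2}DW(F)$ satisfies
\begin{equation}\label{eq:tau}
\tau=N\mathbb A\dn\zeta+\mathbb A\mathsf m(E_N)+\tfrac12D^3W(Z)[\dn\zeta,\dn\zeta,\cdot]+O_\prec(\eps)=N\mathbb A\dn\zeta+O_\prec(1).
\end{equation}

\begin{lemma}\label{lem:stress}
Let $|q|\le2L$ and $h=\mathsf g(E,B)+AZ$ with $A$ skew and $|E|+|B|+|A|\le1$. If $q=0$, assume that $A=0$ and $B=0$. Then
\[
\hat\tau(q)\cdot h=\mathbb SE:\big(iu(q)\otimes q+\hat G_L(q)\big)-\hat v_N(q)\,\mathbb BB:q\otimes q+O_\prec(1/L).
\]
\end{lemma}

\begin{proof}
We treat the terms of \eqref{eq:tau} in $L^2(\gamma_N)$ and then apply Corollary~\ref{cor:poly}. By \eqref{eq:symbol}, \eqref{eq:orth} and \eqref{eq:var}, the linear term contributes $\mathbb SE:iu(q)\otimes q-\hat v_N(q)\mathbb BB:q\otimes q$ up to an error $C\eps L$. The constant term and the mean of the quadratic term contribute only for $q=0$. By \eqref{eq:EN} they then give $\mathbb SE:E_0$.

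For the centered quadratic term write $\dn\zeta(j)=\Omega(\nabla v(\eps j))Z+\varrho(j)$. By \eqref{eq:var}, $\|\hat\varrho(k)\|_{\gamma_N}\le C/L$ for all $k$. Hence the products containing a factor $\varrho$ have Fourier coefficients of variance at most $CL^{-2}\sum_k(1+|k|)^{-2}\le CL^{-2}\log N$. By \eqref{eq:cubic}, what remains is the Fourier coefficient of $\frac12\mathbb SE:(\nabla v\otimes\nabla v-\E_{\gamma_N}\nabla v\otimes\nabla v)$. By \eqref{eq:varv} the expectation is $C_L+O(\eps L)$. Since $\eps L\le1/L$, the lemma follows.
\end{proof}

\subsection{Virtual displacements}
For $f:\Lambda/N\mathcal L\to\R$ let $\mathcal Mf\in\mathcal Y_L$ have the coefficients $\frac{\eps^2}\nu\sum_af(a)e^{-i\eps k\cdot a'}$, so that $v=\eps\mathcal M\zeta_3$. A function on $\mathbb T$ is evaluated at an atom $a$ by inserting $\eps a'$. Given $\phi\in\mathcal Y_K$, let $w:\mathbb T\to\R^2$ be the solution with zero mean of
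\[
\Div\mathbb SE=0,\qquad E:=\sym\nabla w-v\nabla^2\phi .
\]
Thus $\mathbb SE=-\mathcal P(v\nabla^2\phi)$. With $A=\Omega(\nabla\phi)$ and $\chi=\mathcal M(\nabla\phi\cdot\zeta')$ we define a vector field on $\mathcal X_N$ by
\begin{equation}\label{eq:X}
X_\phi(\zeta)(a)=\eps^{-1}\phi\,e_3+A\big(a_3e_3+\eps\zeta(a)\big)+w+\eps\beta_a(E,\nabla^2\phi)-\eps\chi e_3-\text{const},
\end{equation}
where the constant makes the sum over $a$ vanish. The term $\eps A\zeta$ rotates the thermal displacements together with the plate. The field is linear in $\phi$, commutes with simultaneous lattice translations of $\phi$ and $\zeta$, and is affine in $\zeta$. We write $X_\phi(\zeta)=X_\phi(0)+X_\phi'\zeta$ and denote its flow by $\Psi_\phi^t$.

\begin{lemma}\label{lem:X}
\begin{enumerate}
\item[a)] $\Psi^t_\phi$ preserves Lebesgue measure and changes $P_Lv_N$ into $P_Lv_N+t\phi$.
\item[b)] If $\|\phi\|_{C^3}\le K^4$ and $\|\dn\zeta\|_2\le K$, then $\|\Psi_\phi^t\zeta-\zeta\|_*\le K^9$ for $0\le t\le1$.
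\item[c)] The symmetric part of $X_\phi'$ has rank at most $CL^2$ and Euclidean operator norm at most $C\eps\|\phi\|_{C^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) The trace of $X_\phi'$ is a linear functional of $\phi$ which is invariant under translations by $\eps\mathcal L$. These translates of $\phi$ average to zero, so the trace vanishes. Moreover $(A\zeta)_3=\nabla\phi\cdot\zeta'$, and shifts sum to zero over the species. Hence $\eps\mathcal M(X_\phi)_3=\phi$.

b) Taylor's formula gives $\dn X_\phi(0)=AZ+O(\eps\|\phi\|_{C^3})$, so $\|X_\phi(0)\|_*\le C\|\phi\|_{C^3}$. Let $\|\zeta\|_2^2=\eps^2\sum_a|\zeta(a)|^2$. By the discrete Poincaré inequality, $\|v\|_{L^2}\le\eps\|\zeta\|_2\le C\|\dn\zeta\|_2$. We also have
\[
\|w\|_{H^1}+\|E\|_{L^2}\le C\|\phi\|_{C^2}\|v\|_{L^2},\qquad\eps\|\nabla\mathcal Mf\|_{L^2}\le C\sum_i\|f(\cdot+b_i)-f\|_2 .
\]
Term by term, this gives $\|\dn X'_\phi\zeta\|_2\le C\eps\|\phi\|_{C^2}\|\dn\zeta\|_2$. By \eqref{eq:norms} and Gronwall's inequality, $\|\dn\Psi^t_\phi\zeta\|_2\le CK^4$. Using \eqref{eq:norms} again, $\|X_\phi(\Psi_\phi^t\zeta)\|_*\le CK^8$.

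c) Multiplication by $A$ is skew. The other terms of $X_\phi'\zeta$ depend only on $v,\chi\in\mathcal Y_L$, and they are bounded in $\|\cdot\|_2$ by $C\eps\|\phi\|_{C^2}\|\zeta\|_2$.
\end{proof}

\begin{proposition}\label{prop:work}
For $\phi(x)=\cos(k\cdot x)$ or $\sin(k\cdot x)$ with $0<|k|\le K$,
\[
DU(\zeta)X_\phi(\zeta)=DH_L(P_Lv_N)\phi+O_\prec(1/L).
\]
\end{proposition}

\begin{proof}
Frame indifference gives $\tau(j)\cdot A(\eps j)F(j)=0$. Therefore
\[
DU(\zeta)X_\phi=\big\langle\tau\cdot\eps^{-1}(\dn X_\phi-AF)\big\rangle .
\]
We claim that
\begin{equation}\label{eq:test}
\eps^{-1}(\dn X_\phi-AF)=h+\varrho,\qquad h=\mathsf g(E,\nabla^2\phi)+(\skewo\nabla w)Z,\qquad\|\varrho(j)\|_{\gamma_N}\le CK^3/L,
\end{equation}
where $A$ and $h$ are evaluated at $x=\eps j$. We go through the terms of \eqref{eq:X} and measure errors in $L^2(\gamma_N)$.

The terms $\eps^{-1}\phi e_3+a_3Ae_3$ have the discrete gradient $AZ+\eps\mathsf b(\nabla^2\phi)+O(\eps^2K^3)$. The discrete gradient of $\eps A\zeta$ is
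\[
\eps A(x)\dn\zeta+\big[(A(x+\eps c')-A(x))\,\eps\zeta(j+c)\big].
\]
By \eqref{eq:point} and $Ae_3=-\nabla\phi$, the bracket equals $-\eps\mathsf m(v\nabla^2\phi)$ up to $C\eps K^3/L$. Further, $AF=AZ+\eps A\dn\zeta+O(\eps^2K\log N)$. The fields $\nabla w$, $E$ and $h$ have frequencies at most $2L$, and by \eqref{eq:varv}
\begin{equation}\label{eq:hsum}
\sum_q\big(\|\widehat{\nabla w}(q)\|_{\gamma_N}+\|\hat E(q)\|_{\gamma_N}+\|\hat h(q)\|_{\gamma_N}\big)\le CK^2\log N.
\end{equation}
So $w+\eps\beta$ has the discrete gradient $\eps(\mathsf m(\nabla w)+\mathsf r(\beta))$ up to $C\eps^2LK^2\log N$. Finally, $\hat\chi(q)$ is a combination of $k\cdot u(q\pm k)$. Hence $\|\dn\chi(j)\|_{\gamma_N}\le C\eps LK\log N$ by \eqref{eq:var}. As $\eps L\log N\le1/L$, this proves \eqref{eq:test}.

Next we show $\langle\tau\cdot\varrho\rangle\prec1/L$. By \eqref{eq:tau} and Corollary~\ref{cor:poly} it suffices to consider $f=\eps\sum_j\mathbb A\dn\zeta\cdot\varrho$. Its mean under $\gamma_N$ is a translation invariant linear functional of $\phi$, so it vanishes. In terms of a standard Gaussian vector $\xi$ we have $\mathbb A\dn\zeta=M\xi$ and $\varrho=M'\xi+\varrho_0$. Here $\|M\|_{\rm op}\le C$, because $\sum_j|\mathbb A\dn\zeta|^2\le C\|\zeta\|_*^2$. By (G2),
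\[
\Var f\le C\eps^2\big(|M'|^2+|\varrho_0|^2\big)=C\eps^2\sum_j\|\varrho(j)\|_{\gamma_N}^2\le CK^6/L^2.
\]
Thus $f\prec1/L$.

It remains to compute $\langle\tau\cdot h\rangle=\sum_q\hat\tau(q)\cdot\hat h(-q)$. The fields $\nabla^2\phi$ and $\skewo\nabla w$ have zero mean, so Lemma~\ref{lem:stress} applies by linearity. By \eqref{eq:hsum} its errors sum to $O_\prec(1/L)$. The terms containing $u(q)$ drop out since $\Div\mathbb SE=0$. We are left with
\[
\int\mathbb SE:G_L+\int\mathbb B\nabla^2\phi:\nabla^2v=-\int v\,\sigma_L:\nabla^2\phi+\int\mathbb B\nabla^2v:\nabla^2\phi,
\]
which is $DH_L(v)\phi$ by \eqref{eq:DV}.
\end{proof}

\section{Proof of the main result}

\subsection{Outline of the proof}
In \emph{Step 1} we use the flow of $X_\phi$ to exchange the low modes of the deflection with an independent continuum sample. This hardly changes the total energy, which gives part a). \emph{Step 2} makes the static estimates uniform in time. In \emph{Step 3} we test Newton's equations with $X_\phi$ and show that every limit point is a Gibbs solution. \emph{Step 4} proves pathwise uniqueness, and \emph{Step 5} completes parts b) and c).

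\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Step 1: The Gibbs measure.} Let $\gamma^n$ be the law of $P_nv$ under $\gamma$, and let $\mu^K\propto e^{-V_K}\gamma^K$. Its Lebesgue density on $\mathcal Y_K$ is proportional to $e^{-H_K}$. By Lemma~\ref{lem:cont}, $\mu^K$ is within $CK^{-1/2}$ of the law of $P_Kv$ under $\mu$.

Let $(\zeta,l')$ have law $\mu_N\otimes\mu^K$. Put $l=P_Kv_N$, $l^>=(P_L-P_K)v_N$, $\phi=l'-l$ and
\[
\mathcal T(\zeta,l')=(\Psi^1_\phi\zeta,\,l).
\]
By Lemma~\ref{lem:X}a), $\mathcal T$ is the composition of the maps $(\zeta,l')\mapsto(\zeta,l'-P_Kv_N(\zeta))$, $(\zeta,\phi)\mapsto(\Psi_\phi^1\zeta,\phi)$ and $(\zeta,\phi)\mapsto(\zeta,P_Kv_N(\zeta)-\phi)$. So it is a bijection which preserves Lebesgue measure.

By Corollary~\ref{cor:poly} and Lemma~\ref{lem:cont}, outside a negligible set we have $\|\dn\zeta\|_2\le K$ and $|\hat\phi(k)|\le K^{1/2}|k|^{-2}$ for all $k$. In particular $\|\phi\|_{C^3}\le K^4$. By Lemma~\ref{lem:X}b) we may then use Proposition~\ref{prop:work} along the whole path $\Psi^t_\phi\zeta$. Expanding $\phi$ in modes and integrating in $t$, we get
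\[
U(\Psi_\phi^1\zeta)-U(\zeta)=H_L(l'+l^>)-H_L(l+l^>)+O(N^{-1/4}).
\]
The bending energy of $l^>$ cancels. Hence $\mathcal T$ changes $U(\zeta)+H_K(l')$ by
\[
(V_L-V_K)(l'+l^>)-(V_L-V_K)(l+l^>)+O(N^{-1/4}).
\]

The event $|V_L-V_K|>K^{-1/4}$ is $\gamma$-negligible by Lemma~\ref{lem:cont} and (G1). Under $\gamma_N\otimes\gamma^K$, both $l+l^>$ and $l'+l^>$ are stationary Gaussian fields with variances as in \eqref{eq:varv}. Their densities with respect to $\gamma^L$ have $L^2$ norm at most $\exp(C\sum_{|k|\le L}\eps^2|k|^2)\le C$. So both corresponding events are negligible for $\gamma_N\otimes\gamma^K$, and by the Cauchy--Schwarz inequality for $\gamma_N\otimes\mu^K$. Their sections are then $\gamma_N$-negligible for all $l'$ outside a negligible set. By Proposition~\ref{prop:transfer} the events are negligible for $\mu_N\otimes\mu^K$.

Thus the Lebesgue density $f$ of $\mu_N\otimes\mu^K$ satisfies $f\le e^{3K^{-1/4}}f\circ\mathcal T$ outside a negligible set. Changing variables, we obtain for every Borel set $\mathcal A\subset\mathcal Y_K$
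\[
\mu_N(l\in\mathcal A)=(\mu_N\otimes\mu^K)\big(\mathcal T^{-1}(\mathcal X_N\times\mathcal A)\big)\le\mu^K(\mathcal A)+CK^{-1/4}.
\]
This proves a). We have also seen that a $\gamma$-negligible event for $P_Lv$ is $\mu_N$-negligible for $P_Lv_N$.

\medskip
\emph{Step 2: Estimates uniform in time.} Fix $T<\infty$. Before $t_N$ the flow of \eqref{eq:newton} is injective and preserves energy and volume. Therefore
\begin{equation}\label{eq:sub}
\mathbb P_N\big(t<t_N,\ (\zeta,p)(t)\in\mathcal A\big)\le\mathbb P_N(\mathcal A).
\end{equation}
Outside a negligible event $|p(0)|\le N^2$. By conservation of energy the solution then stays, until $t_N$, in the convex set $\mathcal O=\{\max_j|F-Z|\le r_0,\ |p|\le CN^2\}$. On $\mathcal O$ the quantities $\zeta$, $\partial_t\zeta$ and $\partial_tp$ are bounded by $N^C$.

Let $f$ be a function on $\mathcal O$ with Lipschitz constant at most $N^C$ such that $\{|f|>N^{-c}\}$ is negligible. Applying \eqref{eq:sub} on a time grid of mesh $N^{-C'}$ with large $C'$, we see that
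\begin{equation}\label{eq:unif}
\sup_{t<\min(T,t_N)}|f(\zeta(t),p(t))|\le2N^{-c}\quad\text{outside a negligible event.}
\end{equation}
The choice $f=\max_j|F-Z|$ shows that $\{t_N\le T\}$ is negligible. By \eqref{eq:sub}, the law of $(\zeta,p)(t)$ then differs negligibly from $\mathbb P_N$ in total variation, uniformly for $t\le T$.

Under $\mathbb P_N$, any fixed finite set of modes of $\partial_tv_N=\eps^{-2}v_N(p)$ is independent of $\zeta$ and distributed as under $\mathfrak w$. With a), it follows that $(v_N,\partial_tv_N)(t)$ converges in law to $\rho$ for each $t$.

\medskip
\emph{Step 3: The limiting equation.} Fix $k\ne0$, let $\phi=\cos(k\cdot x)$ or $\sin(k\cdot x)$, and consider the momentum $I_\phi=\eps^2p\cdot X_\phi(\zeta)$. By \eqref{eq:newton},
\[
\partial_tI_\phi=-DU(\zeta)X_\phi(\zeta)+p\cdot X_\phi'p,\qquad
I_\phi-\nu\int\phi\,\partial_tv_N=\eps^2p\cdot(X_\phi-\eps^{-1}\phi e_3).
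\]
The Euclidean norm of $X_\phi-\eps^{-1}\phi e_3$ is at most $CN(1+\eps\|\zeta\|_2)\prec N$. Under $\mathbb P_N$ the vector $p$ is standard Gaussian and independent of $\zeta$. So outside a negligible event the right hand side of the second identity is at most $N^{-1/2}$, and $|p\cdot X_\phi'p|\le C\eps L^2$ by Lemma~\ref{lem:X}c). By Proposition~\ref{prop:work}, Lemma~\ref{lem:cont} and the last observation in Step 1, we also have $|DU(\zeta)X_\phi-DH_K(P_Kv_N)\phi|\le2K^{-1/4}$ outside a negligible event.

All these errors are covered by \eqref{eq:unif}. Put $f_n(v)=-\omega(k)^2\hat v(k)+\widehat{\mathcal N_n(v)}(k)$. We conclude that, on an event $\mathcal U_N$ with negligible complement, the solution stays in $\mathcal O$, $t_N>T$, and
\begin{equation}\label{eq:approx}
\nu\,\partial_t\hat v_N(t,k)=\nu\,\partial_t\hat v_N(0,k)+\int_0^tf_K(v_N(s))\,ds+O(N^{-c})\qquad\text{for all }t\le T.
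\end{equation}

Let $f=f_K$, or $f=f_K-f_n$ with $n$ fixed. Then $\|f\|_\gamma\le C$, so $|f(v_N(s))|\le K^{1/16}$ outside a negligible event. On $\mathcal U_N$ we always have $|f(v_N(s))|\le N^C$. By a), Step 2, Lemma~\ref{lem:cont} and (G1),
\begin{equation}\label{eq:mom}
\E\big[1_{\mathcal U_N}|f(v_N(s))|^2\big]\le\|f\|_\mu^2+CK^{-1/8}\le C\|f\|_\gamma^2+CK^{-1/8},\qquad s\le T.
\end{equation}
Hence the integral in \eqref{eq:approx} is bounded in probability in $H^1(0,T)$. As $k$ and $T$ are arbitrary, the laws of $(v_N,\partial_tv_N)$ are tight in $C([0,\infty);\mathcal Z)$.

Let $(v,\dot v)$ be a limit point. It has law $\rho$ at each time by Step 2, and $\partial_t\hat v=\hat{\dot v}$. By \eqref{eq:mom}, replacing $f_K$ with $f_n$ in \eqref{eq:approx} causes an error whose supremum over $t\le T$ has expectation at most $Cn^{-1/2}+o(1)$ on $\mathcal U_N$. The function $f_n$ is continuous on $\mathcal Z$, so we may let $N\to\infty$. Then we let $n\to\infty$, using Lemma~\ref{lem:cont}. This gives \eqref{eq:weak}. So every limit point is a Gibbs solution, and in particular Gibbs solutions exist.

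\medskip
\emph{Step 4: Pathwise uniqueness.} This step concerns only \eqref{eq:vK}, and by rescaling time we may assume $\nu=1$. Let $v^1,v^2$ be Gibbs solutions with the same initial data. Superscripts indicate along which solution a function is evaluated. Put
\[
\Xi=\Xi_n^1+\Xi_n^2,\qquad Y=\|Y_n^1\|_{H^{-1}}+\|Y_n^2\|_{H^{-1}},\qquad\mathcal E=\|\mathcal E_n^1\|_{H^{-1}}+\|\mathcal E_n^2\|_{H^{-1}}
\]
and $d=\|z_n^1-z_n^2\|_{H^{-1}}$. Since the solutions are real,
\[
\|P_n(v^1-v^2)\|_{H^1}+\|P_n(\dot v^1-\dot v^2)\|_{H^{-1}}\le C(d+Y).
\]
The group $e^{i\omega t}$ is unitary, and $(\lambda-\lambda_n)P_n$ is uniformly bounded from $H^1$ to $H^{-1}$. Lemmas~\ref{lem:lip} and \ref{lem:nf} therefore give
\[
d(t)\le Y(0)+\int_0^t\big(C\,\Xi\,(d+Y)+\mathcal E\big)\,ds.
\]
By Gronwall's inequality, for $t\le1$,
\[
d(t)\le\Big(Y(0)+\int_0^1(C\,\Xi Y+\mathcal E)\,ds\Big)\exp\Big(C\int_0^t\Xi\,ds\Big).
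\]
Both solutions have law $\rho$ at every time. By the two lemmas, the first factor has expectation at most $Cn^{-c_2}$ for some $c_2>0$, and $\int_0^t\Xi\,ds\le2C_1t\log n+1$ with probability tending to one. Thus there is a deterministic $t_0>0$ such that $d(t)+Y(t)\to0$ in probability as $n\to\infty$ for each $t\le t_0$. By continuity the solutions agree on $[0,t_0]$ almost surely. Time shifts of Gibbs solutions are Gibbs solutions, so they agree for all times.

\medskip
\emph{Step 5: The flow.} Given the laws of two Gibbs solutions, realize them with the same initial data and conditionally independent given these data. By Step 4 they coincide. So for $\rho$-almost every datum both conditional laws are the same Dirac mass. This defines $\Phi$ and shows that all Gibbs solutions have the same law. The maps $\Phi_t$ preserve $\rho$ by definition, and the flow property follows by considering time shifts. For $r<1$, Lemma~\ref{lem:cont} gives $\mathcal N(v)\in L^1_{\rm loc}([0,\infty);H^{r-2})$ almost surely. Duhamel's formula then shows continuity in $H^r\times H^{r-2}$. This proves b).

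Finally, the tight sequence of Step 3 has only one limit point. Together with Step 2 this proves c).
\end{proof}

\section{The non-stationary case}
Since the limiting evolution is deterministic, Theorem~\ref{thm:main} extends to initial states out of equilibrium.

\begin{theorem}\label{thm:noneq}
Assume {\rm(W1)--(W4)}. Let $(\zeta,p)$ solve \eqref{eq:newton} with initial law $f_N\mathbb P_N$, where the probability densities $f_N$ are uniformly integrable. Suppose that $(v_N,\partial_tv_N)(0)$ converges in law to a measure $\rho'$. Then $\rho'\ll\rho$, the probability of $t_N\le T$ tends to zero for every $T$, and $(v_N,\partial_tv_N)$ converges in law to the solution $\Phi(z)$ of \eqref{eq:vK}, where $z$ has law $\rho'$.
\end{theorem}

For example, one may add a fixed smooth macroscopic vertical velocity field with zero mean to the thermal state. This shifts $p$ by a vector of bounded Euclidean norm, so the densities are bounded in $L^2(\mathbb P_N)$.

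\begin{proof}
For every measurable $0\le g\le1$ and every $R$ we have $\int gf_N\,d\mathbb P_N\le R\int g\,d\mathbb P_N+\delta(R)$, where $\delta(R)\to0$ as $R\to\infty$ independently of $N$. With Theorem~\ref{thm:main}c) this gives the claim on $t_N$ and the tightness of the paths. Taking for $g$ continuous functions of the path, we see that every limit law is absolutely continuous with respect to the law of the Gibbs solution. In particular $\rho'\ll\rho$, and almost every limit path is the image of its initial value under $\Phi$. Since the initial value has law $\rho'$, this determines the limit.
\end{proof}

\end{document}
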